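\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,url}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\CP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\del}{\partial}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Griff}{\operatorname{Griff}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\renewcommand{\cong}{\simeq}

\begin{document}

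\title{Every finite abelian group is a Griffiths group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that each finite abelian group is isomorphic to the third Griffiths group of a smooth complex projective variety.
In particular, a Griffiths group can be finite without being zero.
To our knowledge, no nonzero Griffiths group of a smooth complex projective variety had been determined before.
\end{abstract}

\maketitle

\section{Introduction}

For a smooth complex projective variety $X$, let $\Griff^i(X)$ be the quotient of the nullhomologous cycles of codimension $i$ by the algebraically trivial ones.
Since Griffiths \cite{Gri} discovered that this group can be nonzero, most results about it have been lower bounds.
It can have infinite rank by Clemens \cite{Cle}, and it can be infinite modulo every prime by Totaro \cite{Tot16}.
Torsion classes were found by Schoen \cite{Scho}, Totaro \cite{Tot97} and Soul\'e--Voisin \cite{SV}.
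Schreieder \cite{Sch} proved that the $2$-torsion can be infinite, and Alexandrou \cite{Ale} extended this to torsion of any order.
A recent rationally connected example is due to Lange \cite{Lan}.

Upper bounds are scarce.
There are vanishing theorems, such as \cite{BS} and \cite{TX}, and $\Griff^2(X)[n]$ is finite by Merkurjev--Suslin \cite{MS}.
As pointed out at the beginning of \cite{Sch}, this has not sufficed to compute a single nonzero Griffiths group.
It seems to have been unknown even whether such a group can be finitely generated.

\subsection{Main result}
In this paper we construct varieties for which upper and lower bounds meet.

\begin{theorem}\label{thm:A}
For every finite abelian group $A$ there is a smooth complex projective variety $X$ with $\CH_0(X)\cong\Z$ and
$$
\Griff^3(X)\cong A .
$$
If $A$ has exponent $n\geq 2$, one can take $\dim X=n^2+4$.
\end{theorem}

The theorem describes the whole Griffiths group, not only its torsion subgroup.
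For varieties with $\CH_0\cong \Z$ the codimension is the smallest possible, because $\Griff^2$ then vanishes \cite{BS}.
In higher codimension we obtain the following.

\begin{corollary}\label{cor:rational}
For every finite abelian group $A$ and every $i\geq4$ there is a rational smooth complex projective variety $X$ with $\Griff^i(X)\cong A$.
\end{corollary}

\subsection{A surjectivity theorem}
The torsion classes in \cite{SV,Sch,Ale} are exterior products $c_1(L)\times\gamma$, where $L$ is a torsion line bundle.
Those papers show that such products are nonzero.
We find a variety $Y$ for which there are no other classes.

\begin{theorem}\label{thm:B}
For every $n\geq2$ there are a unirational smooth complex projective variety $Y$ of dimension $n^2+2$ and a class $\gamma\in\CH^2(Y)$ with the following properties.
\begin{enumerate}
\item For every smooth complex projective surface $S$ with $\CH_0(S)\cong\Z$, exterior product gives a surjection
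$$
\Pic(S)[n]\longrightarrow \Griff^3(S\times Y),\qquad L\longmapsto [c_1(L)\times\gamma].
$$
\item For every finite abelian group $A$ of exponent $n$ there is such a surface with $\Pic(S)[n]\cong A$ for which this map is bijective.
\end{enumerate}
\end{theorem}

Together with the injectivity theorem of \cite{Sch}, this gives the following example.

\begin{corollary}\label{cor:Enriques}
Let $Y$ be the sixfold obtained for $n=2$ and let $S$ be a very general Enriques surface.
Then $\Griff^3(S\times Y)\cong\Z/2$, with generator $[K_S\times\gamma]$.
\end{corollary}

\subsection{A fibration in reduced norm hypersurfaces}\label{subsec:Y}
Let $a,b,z$ be variables and put
$$
P:=a+b+\frac1{ab},\qquad \lambda:=1+\frac1P,\qquad c:=\frac{z(z-\lambda)}{z-1}.
$$
Let $U\subset \Gm^2\times\A^1$ be the open subset on which $P$, $P+1$, $z$, $z-1$ and $z-\lambda$ are invertible.
Let $D$ be the symbol algebra $(a,b)$ of degree $n$, and let $Y^\circ\to U$ be the smooth affine fibration
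$$
\Nrd(x)=c,\qquad x\in D .
$$
The variety $Y$ will be a smooth projective compactification of $Y^\circ$.
Let $\xi\in H^3(\C(Y),\Q/\Z)$ be the symbol $(a,b,z)$ modulo $n$.

\begin{theorem}\label{thm:C}
There is a smooth projective compactification $Y$ of $Y^\circ$, defined over $\Qb$, such that:
\begin{enumerate}
\item $\xi$ is unramified, and $m\xi$ extends to a class in $H^3(Y,\Q/\Z)$ only if $n\mid m$;
\item for every field $K\supset\C$, we have
$$
H^4_{nr}(Y_K,\Q/\Z)=H^4(K,\Q/\Z)+K^*\cdot\xi ;
$$
\item $\Griff^3(Y)$ is torsion and $H^5(Y,\Q)=N^2H^5(Y,\Q)$, where $N^*$ is the coniveau filtration.
\end{enumerate}
\end{theorem}

The construction is modelled on that of Colliot-Th\'el\`ene--Ojanguren \cite{CTO}, see also \cite{Aso}: a symbol is written as a sum of two symbols with disjoint ramification, and is then split.
What is new is mainly item (2), which determines all unramified classes of the next degree over every field extension.

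\subsection{Outline of the argument}
Following Voisin \cite{Voi} and Ma \cite{Ma}, we identify $\Griff^3(S\times Y)$ with the quotient of $H^4_{nr}(S\times Y,\Q/\Z)$ by the classes that extend to $S\times Y$.
This requires item (3) of Theorem \ref{thm:C}, which is not a birational property.
We obtain it from a compactification in which $\CH_0$ of each boundary divisor is supported on a surface.

Item (2), applied to $K=\C(S)$, shows that each unramified class has the form $h\cup\xi$ with $h\in H^1(S,\Z/n)$.
To prove (2), we first show that the generic fibre of $Y^\circ\to U$ has no codimension three cycles up to rational equivalence.
It follows that its unramified classes of degree four come from the base, up to multiples of a single class.
A scaling argument near $a=b=z=0$ eliminates that class.
What remains is a computation with residues on $K(a,b,z)$.

Finally, we show that $h\cup\xi$ does not extend when $h\neq0$ and $S$ is a suitable elliptic surface.
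Here we degenerate $S$ until $h$ acquires a residue.
This is a method of Gabber, used in a similar way in \cite{CT19}; see also \cite{BO}.
It reduces the assertion to item (1).

\section{Preliminaries}

\subsection{Conventions}
All fields contain $\Qb$, and $n\geq2$ is fixed.
We trivialize $\Q/\Z(1)$ and write $H^i(X):=H^i_{\et}(X,\Q/\Z)$.
For a field $F$, the group $H^*(F)$ is a module over Milnor $K$-theory, and $\{f\}\eta$ denotes the product of $f\in F^*$ with $\eta$.
By the norm residue theorem \cite{Voe}, $H^i(F,\Z/n)=H^i(F)[n]$.
Symbols in this group are written $(f_1,\dots,f_i)$.

For a field $L$ we have $H^i(L((t)))=H^i(L)\oplus\{t\}H^{i-1}(L)$.
The projection $s_t$ to the first summand is functorial in $L$.
It satisfies $s_t(\{t^mu\}\eta)=\{u(0)\}s_t(\eta)$ for $u\in L[[t]]^*$.

\subsection{Unramified cohomology}
We refer to \cite{CT95} for the following facts.
For a smooth variety $X$ over $K$, \emph{not necessarily proper}, let $H^i_{nr}(X)\subset H^i(K(X))$ be the group of classes with zero residue along all prime divisors of $X$.
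It is the group of sections of the Zariski sheaf associated to $H^i$, and so its elements can be pulled back along arbitrary morphisms.

We call the classes in the image of $H^i(X)\to H^i_{nr}(X)$ \emph{global}.
Among smooth projective varieties, $H^i_{nr}$ is a birational invariant.
So is its subgroup of global classes, as one sees by pulling back to a common resolution and pushing forward.

If $p_1,\dots,p_r$ are distinct elements of a field $k$, then each $\eta\in H^i_{nr}(\A^1_k\setminus\{p_1,\dots,p_r\})$ can be written uniquely as
\begin{equation}\label{eq:line}
\eta=\eta_0+\sum_j\{z-p_j\}\rho_j,\qquad \eta_0\in H^i(k),\quad\rho_j\in H^{i-1}(k).
\end{equation}
Applying this twice, we get
\begin{equation}\label{eq:torus}
H^i_{nr}(\mathbb G^2_{m,K})=H^i(K)\oplus\{a\}H^{i-1}(K)\oplus\{b\}H^{i-1}(K)\oplus\{a,b\}H^{i-2}(K).
\end{equation}

\begin{lemma}\label{lem:points}
Let $X$ be smooth and projective over $K$.
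Let $\eta\in H^i_{nr}(X)$ and let $x\in X(\Omega)$ for a field $\Omega\supset K$.
\begin{enumerate}
\item The class $x^*\eta$ has zero residue at each discrete valuation of $\Omega$ that is trivial on $K$.
\item If $\Omega=L((t))$, where $L$ is a rational function field over $K$, then $x^*\eta\in H^i(K)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By properness, $x$ extends to the valuation ring, and so $x^*\eta$ comes from the cohomology of that ring.
This proves (1).
In (2), it shows that $x^*\eta$ lies in $H^i(L[[t]])=H^i(L)$ and equals $x_0^*\eta$, where $x_0\in X(L)$ is the reduction of $x$.
By (1), $x_0^*\eta$ is unramified over $K$, hence constant.
\end{proof}

\subsection{\'Etale motivic cohomology}
Let $X$ be a smooth variety.
The Beilinson--Lichtenbaum conjecture, proved in \cite{Voe}, gives an exact sequence
\begin{equation}\label{eq:BL}
H^5_{\et}(X,\Z(3))\longrightarrow H^4_{nr}(X)\stackrel{\epsilon}\longrightarrow\CH^3(X)\longrightarrow H^6_{\et}(X,\Z(3)),
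\end{equation}
see \cite[\S2]{Kah12}.
It comes from the cone of the comparison map between $\Z(3)$ and its \'etale version in the category of effective motives.
Hence Chow correspondences of degree zero act on it when $X$ is projective.

The image of the Bockstein map $\delta:H^{j-1}(X)\to H^j_{\et}(X,\Z(3))$ contains all torsion classes.
For $j=5$, the composition of $\delta$ with the first map in \eqref{eq:BL} is the restriction map, up to sign.

With finite coefficients, the same theorem gives exact sequences
\begin{equation}\label{eq:BLn}
H^{j+1}(X,\Z/n)\longrightarrow H^{j+1}_{nr}(X)[n]\stackrel{d}\longrightarrow H^{j+2}_{M}(X,\Z/n(j)),
\end{equation}
where $H_M$ is motivic cohomology.
For $j=2$, the last group is $\CH^2(X)/n$.

\section{Product maps}

In this section, $S$ and $Y$ are smooth complex projective varieties and $X:=S\times Y$.

\begin{lemma}\label{lem:product}
Let $\xi\in H^3_{nr}(Y)[n]$ and let $\gamma\in\CH^2(Y)$ be a lift of $d(\xi)$.
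If $h\in H^1(S,\Z/n)$ corresponds to $L\in\Pic(S)[n]$, then
$\epsilon(h\cup\xi)=\pm c_1(L)\times\gamma$.
\end{lemma}
\begin{proof}
We have $H^1(S,\Z/n)=H^1_M(S,\Z/n(1))$.
Multiplication by $h$ thus maps the triangle defining \eqref{eq:BLn} for $j=2$ to the one for $j=3$.
Hence $d(h\cup\xi)=\pm h\times\gamma$.
Up to sign, $\epsilon$ is the composition of $d$ with the Bockstein map $H^5_M(X,\Z/n(3))\to\CH^3(X)$.
Since $\gamma$ is integral, the latter sends $h\times\gamma$ to $\pm c_1(L)\times\gamma$.
\end{proof}

The next result is a variant of the theorems in \cite{Voi,Ma}.

\begin{proposition}\label{prop:Griff}
Suppose that $S$ is a surface and that $\CH_0(S)\cong\CH_0(Y)\cong\Z$.
Suppose further that $H^4_{nr}(Y)=0$, that $\Griff^3(Y)$ is torsion, and that $H^5(Y,\Q)=N^2H^5(Y,\Q)$.
Then $\epsilon$ induces a surjection $H^4_{nr}(X)\to\Griff^3(X)$, whose kernel consists of the global classes.
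\end{proposition}
\begin{proof}
We have $p_g(S)=q(S)=0$.
By \cite[\S2]{GO}, the integral Chow motive of $S$ is a direct sum of Tate motives and of a motive whose projector $\pi$ is torsion.
Put $p:=\pi\times\Delta_Y$.
Then $p$ is a torsion projector on $X$, and $1-p$ cuts out a sum of motives $M(Y)(j)[2j]$ with $0\leq j\leq2$.
By \cite{BS}, $\Griff^2(Y)=0$ and $H^3(Y,\Q)=N^1H^3(Y,\Q)$.
It follows that $\Griff^3(X)$ is torsion and that $H^5(X,\Q)=N^2H^5(X,\Q)$.

The cycles in the image of $\epsilon$ are nullhomologous by \eqref{eq:BL}.
Conversely, let $Z\in\CH^3(X)$ be nullhomologous.
A multiple of $Z$ is algebraically trivial, and algebraically trivial classes form a divisible group.
So we may assume that $Z$ is torsion in $\CH^3(X)$.
Its class in $H^6_{\et}(X,\Z(3))$ is then $\delta(y)$ for some $y\in H^5(X)$.
Since $Z$ is nullhomologous, $y$ lies in $H^5(X,\Z)\otimes\Q/\Z$.

By the coniveau condition, there is a morphism $f:X'\to X$, with $X'$ smooth projective of pure dimension $\dim X-2$, such that $f_*:H^1(X',\Q)\to H^5(X,\Q)$ is onto.
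Thus $y=f_*y'$ for some
$$
y'\in H^1(X',\Z)\otimes\Q/\Z=\Pic^0(X')_{\rm tors}.
$$
Subtracting from $Z$ the pushforward of the corresponding algebraically trivial divisor, we get a cycle with zero class in $H^6_{\et}(X,\Z(3))$.
By \eqref{eq:BL}, this proves surjectivity.

Global classes lie in the kernel of $\epsilon$.
For the converse, note that $H^4_{nr}$ vanishes on $M(Y)$ by assumption, and on its positive twists because $H^4_{nr}(Y\times\CP^2)=H^4_{nr}(Y)$.
So $p$ acts as the identity on $H^4_{nr}(X)$.
Suppose that $\epsilon(\eta)$ is algebraically trivial.
As $p$ is torsion, it kills divisible classes, and so $\epsilon(\eta)=p\,\epsilon(\eta)=0$.
Hence $\eta$ lifts to some $x\in H^5_{\et}(X,\Z(3))$.
Then $px$ is a torsion lift of $\eta$, and therefore $\eta$ is global.
\end{proof}

\section{Reduced norm hypersurfaces}

Let $D$ be a central simple algebra of degree $n$ over a field $F$ and let $c\in F^*$.
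The hypersurface $W=\{\Nrd=c\}\subset D$ is a torsor under $\SL_1(D)$.
It becomes isomorphic to $\SL_n$ over every splitting field of $D$.
We use the following form of the theory of the Rost invariant, see \cite[Part II, \S\S8--11]{GMS} and \cite{GQ}.

\begin{theorem}[Rost]\label{thm:Rost}
There is an exact sequence
$$
0\longrightarrow H^1(W,\mathcal K_2)\longrightarrow H^1(W_{\bar F},\mathcal K_2)\longrightarrow H^3(F)\longrightarrow H^3(F(W)).
$$
Here $H^1(W_{\bar F},\mathcal K_2)\cong\Z$, and its image in $H^3(F)$ is generated by $\{c\}[D]$.
\end{theorem}

\begin{lemma}\label{lem:CH3}
If $\{c\}[D]$ has order $n$, then $\CH^3(W)=0$.
\end{lemma}
\begin{proof}
For a simply connected semisimple group $G$ acting on a smooth variety, the forgetful map from $G$-equivariant $K_0$ to $K_0$ is onto, by Merkurjev \cite{Mer}.
As $W$ is a torsor, its equivariant $K_0$ is $K_0(F)$.
Hence $K_0(W)=\Z$, cf.\ \cite{Sus}.

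In the Brown--Gersten--Quillen spectral sequence, $\CH^3(W)$ is therefore killed by the differentials that enter it.
These come from $H^1(W,\mathcal K_2)$ and from $H^0(W,\mathcal K_1)$.
The second one vanishes, since units lift to $K_1(W)$.
The first one vanishes if the edge map $SK_1(W)\to H^1(W,\mathcal K_2)$ is onto, which we now check.

Left multiplication by the tautological element $x$ is an automorphism of $D\otimes\mathcal O_W$ with constant determinant $c^n$.
After subtracting the class of $c^n$, it defines an element of $SK_1(W)$.
Over $\bar F$ this is $n$ times the class of the tautological matrix on $\SL_n$.
That class maps to a generator of $H^1(\SL_n,\mathcal K_2)\cong\Z$, see \cite{Sus}.
By Theorem \ref{thm:Rost}, $H^1(W,\mathcal K_2)$ is the subgroup $n\Z$.
So the edge map is onto.
\end{proof}

Now let $F_u:=\C(a,b,c)$, where $a,b,c$ are independent variables, and let $W$ be the hypersurface over $F_u$ given by $D=(a,b)$ and $c$.
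The following computation is similar to Kahn's for the group $\SL_1(D)$ itself \cite{Kah10}.
For $n=2$, compare \cite{KRS}.

\begin{proposition}\label{prop:omega}
There is a class $\omega\in H^4_{nr}(W)$ with the following property.
If $F\supset F_u$ is a field over which $(a,b,c)$ has order $n$, then $H^4_{nr}(W_F)$ is generated by $\omega$ and the image of $H^4(F)$.
\end{proposition}
\begin{proof}
Let $\mathcal Q$ be the cone of $R\Gamma_{\et}(\bar F,\Z(3))\to R\Gamma_{\et}(W_{\bar F},\Z(3))$, viewed as a complex of Galois modules.
Since $H^{j+1}_{\et}(F,\Z(3))=H^j(F)$ for $j\geq4$, there is an exact sequence
\begin{equation}\label{eq:Q}
H^4(F)\longrightarrow H^5_{\et}(W_F,\Z(3))\longrightarrow H^5(F,\mathcal Q)\longrightarrow H^5(F).
\end{equation}
The motive of $\SL_n$ is $\bigotimes_{j=2}^n\big(\Z\oplus\Z(j)[2j-1]\big)$, see \cite{Pus,Shi}.
Hence $\mathcal Q$ has no cohomology below degree $4$, and $H^4(\mathcal Q)=\bar F^*\otimes\Z$.
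Moreover, $H^5(\mathcal Q)$ is $\Z$ for $n\geq3$ and zero for $n=2$.

Let $F'$ be the function field of the Severi--Brauer variety of $D$.
This is a regular extension of $F$ over which the above decomposition of the motive of $W$ is defined.
It follows that the Galois group acts trivially on both copies of $\Z$.
It also follows that the differential
$$
d_F:H^5(\mathcal Q)\longrightarrow H^2(F,\bar F^*)=\Br(F)
$$
takes values in $\ker(\Br(F)\to\Br(F'))=\Z\cdot[D]$.
By Hilbert's Theorem 90, $H^5(F,\mathcal Q)=\ker(d_F)$.
The class $[D]$ has order $n$ over both $F_u$ and $F$.
Therefore
$$
H^5(F_u,\mathcal Q)\longrightarrow H^5(F,\mathcal Q)
$$
is an isomorphism of cyclic groups.

Since $H^5(F_u)=0$, a generator lifts to a class $\tilde\omega\in H^5_{\et}(W,\Z(3))$.
By \eqref{eq:Q}, $H^5_{\et}(W_F,\Z(3))$ is generated by $\tilde\omega$ and $H^4(F)$.
This group surjects onto $H^4_{nr}(W_F)$, by \eqref{eq:BL} and Lemma \ref{lem:CH3}.
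We take for $\omega$ the image of $\tilde\omega$.
\end{proof}

\section{Unramified cohomology of the norm fibration}\label{sec:nr}

We return to the notation of Section \ref{subsec:Y}.
In this section, $Y$ is any smooth projective compactification of $Y^\circ$.
By Theorem \ref{thm:Rost}, the symbol $(a,b,c)$ vanishes in $\C(Y)$.
Thus
\begin{equation}\label{eq:two}
\xi=(a,b,z)=-(a,b,z')\in H^3(\C(Y)),\qquad\text{where}\quad z':=\frac{z-\lambda}{z-1}.
\end{equation}

\subsection{Degree three}

\begin{lemma}\label{lem:unram}
The class $\xi$ is unramified on $Y$.
\end{lemma}
\begin{proof}
Let $v$ be the valuation of a prime divisor of $Y$ and put $k:=\C(a,b)$.
Suppose that $v$ is trivial on $k$.
Then $z$ or $z'$ is a unit at $v$, because their divisors on $\CP^1_k$ are disjoint.
By \eqref{eq:two}, $\xi$ is a symbol of units.

Now suppose that $v$ is nontrivial on $k$, with completion $\hat k$.
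We may assume that $(a,b)\neq0$ over $\hat k$.
The residue field of $\hat k$ has transcendence degree at most one.
So, by Tsen's theorem, $a$ and $b$ are not both units.

The three monomials in $P$ have product $1$.
Their minimal valuation is thus negative, and it is attained at most twice.
If $v(P)\geq0$, the ratio of two of them is congruent to $-1$.
One of $a/b$, $a^2b$, $ab^2$ is then an $n$-th power in $\hat k$.
This is impossible, because
$$
(a,b)=(a/b,b)=(a,a^2b)=(ab^2,b).
$$
Hence $v(\lambda-1)=-v(P)>0$.

If $v(z-1)>0$, then $z$ is congruent to $1$.
Otherwise, $z'=1-(\lambda-1)/(z-1)$ is congruent to $1$.
In both cases, $\xi$ vanishes over the completion of $\C(Y)$ at $v$.
\end{proof}

\begin{proposition}\label{prop:nonglobal}
If $m\xi$ is global on $Y$, then $n\mid m$.
In particular, $\xi$ has order $n$.
\end{proposition}
\begin{proof}
Put $k:=\C(a,b)$.
Let $\mathcal W\to\A^1_k\setminus\{1\}$ be the variety of pairs $(z,x)$ with $\Nrd(x)=c(z)$, where $x\in D$ has corank at most one after splitting $D$.
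This is a smooth morphism.
By birational invariance, $m\xi$ extends to a class $\theta\in H^3(\mathcal W)$.
Let $\mathcal W^\circ$ be the part of $\mathcal W$ over $\A^1_k\setminus\{0,1,\lambda\}$.
Its geometric fibres are isomorphic to $\SL_n$, and so their $H^1$ and $H^2$ vanish.

We claim that $\theta$ vanishes on these fibres.
As their cohomology groups form a local system, it is enough to check this for one fibre.
Embed $k$ into $\C$ as an abstract field.
Near $z=\lambda$, the function $c$ is a local coordinate.
The part of $\mathcal W(\C)$ over a small disc around $\lambda$ is therefore
$$
\{x\in M_n(\C)\ :\ |\det x|<\varepsilon,\ \operatorname{corank}(x)\leq1\}.
$$
This is the complement of an analytic subset of complex codimension four in a star-shaped domain.
Its $H^3$ is zero, and the claim follows.
By the Leray spectral sequence, $\theta|_{\mathcal W^\circ}$ is the pullback of a class $\theta_0\in H^3(\A^1_k\setminus\{0,1,\lambda\})$.

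Let $p\in\{0,\lambda\}$.
Since $\theta$ is defined along the fibre $\mathcal W_p$, the residue $\del_p\theta_0\in H^2(k)$ maps to zero in $H^2(\mathcal W_p)$.
Geometrically, $\mathcal W_p$ is the connected variety of matrices of corank one.
It is a smooth divisor with complement $\GL_n$ in the variety $M'$ of matrices of corank at most one.
As $H^2(\GL_n)=H^3(M')=0$, the Gysin sequence gives $H^1(\mathcal W_{p,\bar k})=0$.
So $H^2(k)\to H^2(\mathcal W_p)$ is injective, and $\del_p\theta_0=0$.

The class $m(a,b,z)-\theta_0\in H^3(k(z))$ vanishes in $\C(Y)$.
By Theorem \ref{thm:Rost}, it equals $m'(a,b,c)$ for some integer $m'$.
The residue at $z=\lambda$ gives $m'(a,b)=0$.
The residue at $z=0$ then gives $m(a,b)=0$ in $H^2(k)$.
Hence $n\mid m$.
\end{proof}

\subsection{Degree four}

\begin{proposition}\label{prop:H4}
For every field $K\supset\C$, we have $H^4_{nr}(Y_K)=H^4(K)+K^*\cdot\xi$.
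\end{proposition}
\begin{proof}
One inclusion follows from Lemma \ref{lem:unram}.
For the other, let $\eta\in H^4_{nr}(Y_K)$.
Consider the fields
$$
k:=K(a,b)\ \subset\ F_0:=K(a,b,c)\ \subset\ F:=K(a,b,z).
$$
They satisfy $F_u\subset F_0$ and $K(Y)=F(W)$.
The field $L:=F_0(W)$ is rational over $K$, generated by $a$, $b$ and the coordinates of $x\in D$.
Taking residues shows that $(a,b,c)$ has order $n$ over $F$ and over $F_0((t))$.

\medskip\noindent
\textbf{Step 1.} \emph{The class $\eta$ comes from $H^4(F)$.}

By Proposition \ref{prop:omega}, $\eta\equiv m\omega$ modulo $H^4(F)$ for some integer $m$.
We will show that $m\omega\in H^4(L)$ comes from $H^4(F_0)$.

There is a $K$-embedding $\varphi:F\to F_0((t))$ with
$$
\varphi(a)=t^na,\qquad\varphi(b)=t^nb,\qquad\varphi(c)=t^nc.
$$
Indeed, the first two conditions give $\varphi(\lambda)\equiv1$ modulo $t$.
So the equation $z(z-\varphi(\lambda))=t^nc(z-1)$ has a solution in $tF_0[[t]]$, by Hensel's lemma.
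Let $\psi:F_0\to F_0((t))$ be the inclusion, and let $W_\varphi$ and $W_\psi$ be the corresponding base changes of $W$.
The algebras $(a,b)$ and $(t^na,t^nb)$ are isomorphic, and $x\mapsto tx$ gives an isomorphism $W_\psi\cong W_\varphi$.
We obtain embeddings
$$
K(Y)\subset F_0((t))(W_\varphi)\cong F_0((t))(W_\psi)\subset L((t)).
$$

By Lemma \ref{lem:points}, the image of $\eta$ in $H^4(L((t)))$ lies in $H^4(K)$.
Hence the image of $m\varphi^*\omega$ comes from $H^4(F_0((t)))$.
By Proposition \ref{prop:omega}, applied to $\varphi$, the class $\psi^*\omega$ is a multiple of $\varphi^*\omega$ modulo $H^4(F_0((t)))$.
So the image of $m\psi^*\omega$ in $H^4(L((t)))$ comes from $H^4(F_0((t)))$ as well.
Applying $s_t$, we find that $m\omega$ comes from $H^4(F_0)$.

\medskip
From now on we regard $\eta$ as an element of $H^4(F)$.
We are free to change it by classes $\{f\}(a,b,c)$ with $f\in F^*$.

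\medskip\noindent
\textbf{Step 2.} \emph{We may assume that $\eta\in H^4_{nr}(U_K)$.}

Let $Z\subset U_K$ be a prime divisor.
The morphism $Y^\circ\to U$ is smooth with geometrically integral fibres.
So $\del_Z\eta$ vanishes in the function field of the fibre over the generic point of $Z$.
By Theorem \ref{thm:Rost}, $\del_Z\eta=m_Z(a,b,c)|_Z$, where we may take $m_Z=0$ for almost all $Z$.
Since $\Pic(U_K)=0$, there is a function $f$ with divisor $\sum m_ZZ$.
We subtract $\{f\}(a,b,c)$ from $\eta$.

\medskip
By \eqref{eq:line}, we can now write
$$
\eta=\eta_0+\{z\}\rho_0+\{z-1\}\rho_1+\{z-\lambda\}\rho_\lambda,\qquad \eta_0\in H^4(k),\quad\rho_p\in H^3(k).
$$

\medskip\noindent
\textbf{Step 3.} \emph{We have $\eta_0\in H^4_{nr}(\mathbb G^2_{m,K})$, and $\rho_p=(a,b,u_p)$ for some $u_p\in K^*$.}

Suppose that a field $k'\supset k$ splits $D$.
Then $W$ has a point over $k'(z)$.
By Lemma \ref{lem:points}, $\eta_{k'(z)}$ is unramified at all discrete valuations that are trivial on $K$.
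In particular, each $\rho_p$ vanishes over $k'$.

Let $Z\subset\mathbb G^2_{m,K}$ be a prime divisor.
Suppose first that $P(P+1)$ does not vanish on $Z$.
Then $0,1,\lambda$ have distinct images in $K(Z)$, and $\eta$ has zero residue along $Z\times\A^1$ by Step 2.
The uniqueness in \eqref{eq:line} gives $\del_Z\eta_0=0$ and $\del_Z\rho_p=0$.

If $P(P+1)$ vanishes on $Z$, then $Z$ comes from a curve over $\C$.
By Tsen's theorem, the completion $\hat k$ of $k$ at $Z$ splits $D$.
Hence the $\rho_p$ vanish over $\hat k$, and $\eta=\eta_0$ over $\hat k(z)$.
This class is unramified at the Gauss valuation of $\hat k(z)$, so $\del_Z\eta_0=0$.

Thus $\eta_0$ and the $\rho_p$ are unramified on $\mathbb G^2_{m,K}$.
By \eqref{eq:torus},
$$
\rho_p=e_3+\{a\}e_2+\{b\}e_2'+\{a,b\}e_1
$$
with coefficients in $H^*(K)$.
This class vanishes over $K(\sqrt[n]a,b)$ and over $K(a,\sqrt[n]b)$.
Therefore $e_3=e_2=e_2'=0$ and $ne_1=0$, as claimed.

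\medskip\noindent
\textbf{Step 4.} \emph{Conclusion.}

After subtracting $\{c\}(a,b,u_\lambda)$ and renaming $u_0$ and $u_1$, we have
$$
\eta=\eta_0+\{z\}(a,b,u_0)+\{z-1\}(a,b,u_1).
$$
Consider the $K$-embedding $\chi:F\to F((t))$ given by
$$
\chi(a)=ta,\qquad \chi(b)=tb,\qquad \chi(z)=1+tz .
$$
Then $\chi(\lambda-1)$ has valuation $2$.
So $\chi(z)$ and $\chi(z')$ are both congruent to $1$ modulo $t$.
Hence $\chi(c)$ is an $n$-th power, and in particular a reduced norm.
By Lemma \ref{lem:points}, $\chi^*\eta\in H^4(K)$.

By Step 3 and \eqref{eq:torus}, $s_t(\chi^*\eta_0)=\eta_0$.
Applying $s_t$ to $\chi^*\eta$ thus gives
$$
\eta_0+\{z\}(a,b,u_1)\in H^4(K).
$$
The residue at $z=0$ shows that $(a,b,u_1)=0$, and then $\eta_0\in H^4(K)$.
We conclude that $\eta=\eta_0\pm\{u_0\}\xi$.
\end{proof}

\begin{corollary}\label{cor:H4}
We have $H^4_{nr}(Y)=0$.
For every smooth complex projective surface $S$, the map
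$$
H^1(S,\Z/n)\longrightarrow H^4_{nr}(S\times Y),\qquad h\longmapsto h\cup\xi
$$
is surjective.
\end{corollary}
\begin{proof}
The first assertion is the case $K=\C$ of Proposition \ref{prop:H4}.
For $K=\C(S)$ we have $H^4(K)=0$.
So each class in $H^4_{nr}(S\times Y)$ has the form $\{u\}\xi$ with $u\in K^*$.
For a curve $Z\subset S$, its residue along $Z\times Y$ is $v_Z(u)\xi$.
The map $H^3(\C(Y))\to H^3(\C(Z\times Y))$ is injective, and $\xi$ has order $n$.
Hence the divisor of $u$ is divisible by $n$, that is, $(u)\in H^1(S,\Z/n)$.
\end{proof}

\section{A compactification}

Call a complex variety \emph{small} if $\CH_0$ of a smooth projective model is supported on a closed subset of dimension at most two.
A variety dominated by a small one is small.
So is a variety that maps to a variety of dimension at most two, if the components of the general fibres are unirational.
If $E$ is smooth, projective and small, then the decomposition of the diagonal \cite{BS} gives
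\begin{equation}\label{eq:small}
\Griff^2(E)=0\qquad\text{and}\qquad H^3(E,\Q)=N^1H^3(E,\Q).
\end{equation}

We use the functorial resolution of singularities \cite[Chapter 3]{Kol}.
It is projective, it is an isomorphism over the smooth locus, and it commutes with smooth morphisms.
In particular, group actions lift to it.

Let $\tilde U\to U$ be the \'etale cover given by $a=s_1^n$ and $b=s_2^n$, with group $\Gamma=(\Z/n)^2$.
It splits $D$.
We have $Y^\circ=\tilde Y^\circ/\Gamma$, where
$$
\tilde Y^\circ:=\{(u,x)\in\tilde U\times M_n\ :\ \det x=c(u)\}\cong\tilde U\times\SL_n
$$
and where $\Gamma$ acts on $M_n$ by conjugation.
In particular, $Y^\circ$ is unirational of dimension $n^2+2$.

The group $H:=\SL_n\times\SL_n$ acts on $x$ from both sides, and this extends to an action of $H\rtimes\Gamma$.
Let $T:=(\CP^1)^3\supset\tilde U$, with coordinates $s_1,s_2,z$.
Let $V$ be the functorial resolution of the closure of $\tilde Y^\circ$ in $T\times\CP(M_n\oplus\C)$.
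We define $Y$ to be the functorial resolution of $V/\Gamma$.
It is a compactification of $Y^\circ$ and is defined over $\Qb$.

\begin{lemma}\label{lem:fixed}
Every $H$-stable closed subvariety of $V$ is small.
For each subgroup $\Gamma'\neq1$ of $\Gamma$, every component of the fixed locus $V^{\Gamma'}$ is small.
\end{lemma}
\begin{proof}
A Borel subgroup $B\subset H$ has a dense orbit in each fibre of $\tilde Y^\circ\to\tilde U$.
Hence $\C(V)^B=\C(T)$.

Let $Z\subset V$ be an $H$-stable closed subvariety.
We recall a standard argument of Luna and Vust.
Any $f\in\C(Z)^B$ is the ratio of two $B$-eigensections, of equal weight, of a high power of an $H$-linearized ample line bundle.
By complete reducibility, these lift to eigensections on $V$ of the same weight.
So $\C(Z)^B$ is the residue field of the local ring $\mathcal O_{V,Z}\cap\C(T)$.
This field equals $\C(T)$ if $Z$ dominates $T$, and it has transcendence degree at most two otherwise.
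Since $B$ is connected and solvable, $\C(Z)$ is rational over $\C(Z)^B$ by a theorem of Rosenlicht.
Thus $Z$ is small.

Now let $\Sigma$ be a component of $V^{\Gamma'}$, and let $Z$ be the closure of $H\Sigma$.
As $\Gamma$ acts faithfully on $T$, the variety $Z$ does not dominate $T$.
So $\C(Z)^H\subset\C(Z)^B$ has transcendence degree at most two.
Choose a dense $H$-stable open subset $Z^\circ\subset Z$ with a geometric quotient.
It meets $\Sigma$, and $\dim Z^\circ/H\leq2$.

The fibres of $\Sigma\cap Z^\circ\to Z^\circ/H$ have the form $\Sigma\cap O$ for $H$-orbits $O$.
For $y\in O^{\Gamma'}$, the surjection $\operatorname{Lie}(H)\to T_yO$ is $\Gamma'$-equivariant, and so it remains surjective on invariants.
Therefore the orbits of the identity component of $H^{\Gamma'}$ are open in $O^{\Gamma'}$.
That group preserves $\Sigma$.
Hence $\Sigma\cap O$ is a finite union of orbits of a connected linear group.
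Such orbits are unirational, so $\Sigma$ is small.
\end{proof}

\begin{lemma}\label{lem:boundary}
Every prime divisor $E\subset Y\setminus Y^\circ$ is small.
\end{lemma}
\begin{proof}
Choose a subvariety $Z\subset V$ that maps onto the image of $E$ in $V/\Gamma$.
Let $\Gamma'$ be the stabilizer of a general point $y\in Z$.
If $\Gamma'=1$, then $V/\Gamma$ is smooth at the image of $y$.
In this case $Z$ is a component of $V\setminus\tilde Y^\circ$ that dominates $E$.
It is $H$-stable, and Lemma \ref{lem:fixed} applies.

Suppose that $\Gamma'\neq1$, and let $\Sigma\supset Z$ be the component of $V^{\Gamma'}$ through $y$.
Write $T_yV=T_y\Sigma\oplus N$ as representations of $\Gamma'$.
Linearizing the action at $y$, we find a $\Gamma'$-stable Zariski neighbourhood $V'$ of $y$ and morphisms
$$
V/\Gamma\longleftarrow V'/\Gamma'\longrightarrow N/\Gamma'.
$$
The first is \'etale, and the second is smooth and sends $\Sigma':=\Sigma\cap V'$ to the origin.
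Let $\Phi$ be the fibre over the origin of the functorial resolution of $N/\Gamma'$.
Functoriality gives
$$
Y\times_{V/\Gamma}\Sigma'\cong\Sigma'\times\Phi .
$$
As $\Gamma'$ is abelian, $N/\Gamma'$ is toric, and so is its resolution.
The components $\Phi_j$ of $\Phi$ are therefore rational.

The image of $\Sigma'\times\Phi$ in $Y$ is not dense, and it contains a dense subset of $E$.
Since $E$ is a divisor, it is dominated by some $\Sigma'\times\Phi_j$.
This product is small by Lemma \ref{lem:fixed}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Items (1) and (2) were proved in Section \ref{sec:nr}.
For (3), choose a smooth projective $H$-equivariant compactification $\overline{\SL}_n$ of $\SL_n$.
It is spherical, hence cellular.
So $Y':=T\times\overline{\SL}_n$ is a cellular compactification of $\tilde Y^\circ$.

Let $\Pi\subset Y'\times Y$ be the closure of the graph of $\tilde Y^\circ\to Y^\circ$.
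This morphism is finite \'etale of degree $n^2$.
Hence $\Pi\circ\Pi^t$ and $n^2\Delta_Y$ agree on $Y\times Y^\circ$.
As $Y^\circ$ is affine, its complement is a divisor.
Let $\iota_j:E_j\to Y$ be resolutions of its components.
The localization sequence gives
$$
n^2\Delta_Y=\Pi\circ\Pi^t+\sum_j(\operatorname{id}\times\iota_j)_*\Theta_j,\qquad\Theta_j\in\CH^*(Y\times E_j)\otimes\Q.
$$

Let both sides act on $\Griff^3(Y)\otimes\Q$ and on $H^5(Y,\Q)$.
The first term on the right acts as zero, because $Y'$ is cellular.
The others factor through $\Griff^2(E_j)\otimes\Q$ and $H^3(E_j,\Q)$, respectively.
Item (3) now follows from Lemma \ref{lem:boundary} and \eqref{eq:small}.
\end{proof}

\section{Degenerations of elliptic surfaces}

Let $A=\bigoplus_{i=1}^r\Z/m_i$ have exponent $n$, and put $m_0:=n$.
Choose distinct positive integers $y_0,\dots,y_r$.
Let $C$ be the smooth projective curve over $\Qb$ given by
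$$
w^n=\prod_{i=0}^r\left(\frac{y-y_i}{y+y_i}\right)^{n/m_i}.
$$
It is irreducible, because the right hand side has a simple zero at $y_0$.

Fix a $\Qb$-isomorphism of $\C$ with the Puiseux field $\bigcup_N\Qb((q^{1/N}))$.
Let $E=\Gm/q^{\Z}$ be the Tate curve.
Let $\zeta$ be a primitive $n$-th root of unity, with image $e\in E$.
The automorphisms
$$
\sigma(y,w,x)=(y,\zeta w,x+e),\qquad\iota(y,w,x)=(-y,w^{-1},-x)
$$
of $C\times E$ generate a dihedral group $G$ of order $2n$.
Let $S$ be the minimal resolution of the complex surface $(C\times E)/G$.

The function $u=y^2$ defines an elliptic fibration $S\to\CP^1$.
Its fibres over $0$ and $\infty$ have type $I_0^*$.
Its fibre over $y_i^2$ is $m_i$ times a smooth curve, and all other fibres are smooth.
Thus $S$ has Euler number $12$.
As this is positive, $\pi_1(S)$ is the orbifold fundamental group of the base \cite[Theorem II.2.3]{FM}.
In particular,
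$$
H_1(S,\Z)\cong\Big(\bigoplus_{i=0}^r\Z/m_i\Big)\Big/\big\langle(1,\dots,1)\big\rangle\cong A.
$$
Hence $\Pic(S)[n]=H^1(S,\Z/n)\cong A$.
Away from the multiple fibres, each $h\in H^1(S,\Z/n)$ is the pullback of a class
$$
g\in H^1(\CP^1_{\Qb}\setminus\{y_0^2,\dots,y_r^2\},\Z/n).
$$
Moreover, $S$ has irregularity zero and $\chi(\mathcal O_S)=1$, so $p_g(S)=0$.
By \cite{BKL}, $\CH_0(S)\cong\Z$.

\begin{proposition}\label{prop:degeneration}
If $h\in H^1(S,\Z/n)$ and $h\cup\xi$ is global on $S\times Y$, then $h=0$.
\end{proposition}
\begin{proof}
Let $J\subset\CP^1$ be the complement of the points $y=0,\infty,\pm y_i$, and let $C^\circ\subset C$ be its preimage.
The Tate curve extends to a smooth group scheme $\mathcal E$ over $\Qb[[q]]$ with special fibre $\Gm$.
The point $e$ extends to a section that specializes to $\zeta$.
Put
$$
\mathcal S:=(C^\circ\times\mathcal E)/\langle\sigma\rangle .
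$$
This scheme is smooth over $\Qb[[q]]$, and its geometric generic fibre maps dominantly to $S$.
Its special fibre is isomorphic to $J\times\Gm$, by $(y,w,x)\mapsto(y,x/w)$.

By assumption, $g\cup\xi$ extends to a class $\theta$ on the geometric generic fibre of $\mathcal S\times Y$.
For a suitable $t=q^{1/N}$, the class $\theta$ and its equality with $g\cup\xi$ at the generic point are defined over $\Qb((t))$.
The residue of $\{t\}\theta$ along the special fibre is a class
$$
\theta'\in H^4(J\times\Gm\times Y_{\Qb}),
$$
cf.\ \cite[\S4]{Sch}.
Its restriction to the generic point is $g\cup\xi$, because $g$ and $\xi$ are defined over $\Qb$.

Let $g_i\in\Z/n$ be the residue of $g$ at $y_i^2$.
The map $y\mapsto y^2$ is \'etale at $y_i$.
So the residue of $\theta'$ along $y=y_i$ is a class in $H^3(\Gm\times Y_{\Qb})$ that extends $g_i\xi$.
Restricting it to $\{1\}\times Y_{\Qb}$ shows that $g_i\xi$ is global on $Y$.
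By Proposition \ref{prop:nonglobal}, $g_i=0$ for all $i$.
Thus $g$ is unramified on $\CP^1$, and so $g=0$ and $h=0$.
\end{proof}

\section{Proof of Theorems \ref{thm:A} and \ref{thm:B}}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $Y$ be as in Theorem \ref{thm:C}, and let $\gamma\in\CH^2(Y)$ be a lift of $d(\xi)$.
Since $Y$ is unirational, $\CH_0(Y)\cong\Z$.
By Theorem \ref{thm:C} and Corollary \ref{cor:H4}, the remaining assumptions of Proposition \ref{prop:Griff} hold as well.
For every surface $S$ with $\CH_0(S)\cong\Z$, we thus have surjections
$$
\Pic(S)[n]=H^1(S,\Z/n)\longrightarrow H^4_{nr}(S\times Y)\longrightarrow\Griff^3(S\times Y).
$$
By Lemma \ref{lem:product}, their composition is $L\mapsto\pm[c_1(L)\times\gamma]$.
This proves (1).

By Proposition \ref{prop:Griff}, the kernel of the composition consists of those $h$ for which $h\cup\xi$ is global.
For the surface of the previous section it is zero, by Proposition \ref{prop:degeneration}.
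This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
If $A=0$, take $X=\CP^3$.
Otherwise take $X=S\times Y$ as in Theorem \ref{thm:B}(2).
We have $\CH_0(X)\cong\Z$, because this holds for both factors.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rational}]
Suppose that $\Griff^i(X)\cong A$ and $\Griff^j(X)=0$ for $j<i$.
For $i=3$, the variety of Theorem \ref{thm:A} has these properties, by \cite{BS}.
Embed $X$ into a projective space with codimension $s\geq2$, and let $X'$ be the blow-up along $X$.
Then $X'$ is rational and
$$
\Griff^j(X')\cong\bigoplus_{l=1}^{s-1}\Griff^{j-l}(X).
$$
So $X'$ has the same properties with $i+1$ in place of $i$.
The corollary follows by induction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Enriques}]
By Theorem \ref{thm:B}(1), $\Griff^3(S\times Y)$ is generated by the $2$-torsion class $[K_S\times\gamma]$.
By Proposition \ref{prop:nonglobal} and \eqref{eq:BLn}, $\gamma$ is nonzero in $\CH^2(Y)/2$.
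For a very general Enriques surface, \cite[Theorem 1.3]{Sch} states that product with $K_S$ is injective from $\CH^2(Y)/2$ to cycles on $S\times Y$ modulo algebraic equivalence.
So the generator is nonzero.
\end{proof}

\begin{remark}
Our upper bound relies on unramified cohomology with torsion coefficients, after the Griffiths group has been shown to be torsion.
It does not decide whether a Griffiths group can be finitely generated of positive rank, or whether $\Griff^2$ can be finite and nonzero.
\end{remark}

\begin{thebibliography}{Kah12}

\bibitem[Ale]{Ale} T.~Alexandrou, \emph{Torsion in Griffiths groups}, arXiv:2303.04083.

\bibitem[Aso]{Aso} A.~Asok, \emph{Rationality problems and conjectures of Milnor and Bloch--Kato}, Compos. Math. \textbf{149} (2013).

\bibitem[BO]{BO} O.~Benoist and J.~C.~Ottem, \emph{Failure of the integral Hodge conjecture for threefolds of Kodaira dimension zero}, Comment. Math. Helv. \textbf{95} (2020).

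\bibitem[BKL]{BKL} S.~Bloch, A.~Kas and D.~Lieberman, \emph{Zero cycles on surfaces with $p_g=0$}, Compos. Math. \textbf{33} (1976).

\bibitem[BS]{BS} S.~Bloch and V.~Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. \textbf{105} (1983).

\bibitem[Cle]{Cle} H.~Clemens, \emph{Homological equivalence, modulo algebraic equivalence, is not finitely generated}, Publ. Math. IH\'ES \textbf{58} (1983).

\bibitem[CT95]{CT95} J.-L.~Colliot-Th\'el\`ene, \emph{Birational invariants, purity and the Gersten conjecture}, Proc. Sympos. Pure Math. \textbf{58}, Part 1 (1995).

\bibitem[CT19]{CT19} J.-L.~Colliot-Th\'el\`ene, \emph{Cohomologie non ramifi\'ee dans le produit avec une courbe elliptique}, Manuscripta Math. \textbf{160} (2019).

\bibitem[CTO]{CTO} J.-L.~Colliot-Th\'el\`ene and M.~Ojanguren, \emph{Vari\'et\'es unirationnelles non rationnelles: au-del\`a de l'exemple d'Artin et Mumford}, Invent. Math. \textbf{97} (1989).

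\bibitem[FM]{FM} R.~Friedman and J.~Morgan, \emph{Smooth four-manifolds and complex surfaces}, Springer, 1994.

\bibitem[GMS]{GMS} S.~Garibaldi, A.~Merkurjev and J.-P.~Serre, \emph{Cohomological invariants in Galois cohomology}, Univ. Lecture Ser. \textbf{28}, AMS, 2003.

\bibitem[GQ]{GQ} P.~Gille and A.~Qu\'eguiner-Mathieu, \emph{Formules pour l'invariant de Rost}, Algebra Number Theory \textbf{5} (2011).

\bibitem[GO]{GO} S.~Gorchinskiy and D.~Orlov, \emph{Geometric phantom categories}, Publ. Math. IH\'ES \textbf{117} (2013).

\bibitem[Gri]{Gri} P.~Griffiths, \emph{On the periods of certain rational integrals I, II}, Ann. of Math. \textbf{90} (1969).

\bibitem[Kah10]{Kah10} B.~Kahn, \emph{Cohomological approaches to $SK_1$ and $SK_2$ of central simple algebras}, Doc. Math., Extra Vol. Suslin (2010).

\bibitem[Kah12]{Kah12} B.~Kahn, \emph{Classes de cycles motiviques \'etales}, Algebra Number Theory \textbf{6} (2012).

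\bibitem[KRS]{KRS} B.~Kahn, M.~Rost and R.~Sujatha, \emph{Unramified cohomology of quadrics I}, Amer. J. Math. \textbf{120} (1998).

\bibitem[Kol]{Kol} J.~Koll\'ar, \emph{Lectures on resolution of singularities}, Ann. of Math. Stud. \textbf{166}, Princeton, 2007.

\bibitem[Lan]{Lan} J.~Lange, \emph{A rationally connected variety with non-trivial Griffiths group}, arXiv:2612.13540.

\bibitem[Ma]{Ma} S.~Ma, \emph{Torsion 1-cycles and the coniveau spectral sequence}, Doc. Math. \textbf{22} (2017).

\bibitem[Mer]{Mer} A.~Merkurjev, \emph{Comparison of the equivariant and the standard $K$-theory of algebraic varieties}, St. Petersburg Math. J. \textbf{9} (1998).

\bibitem[MS]{MS} A.~Merkurjev and A.~Suslin, \emph{$K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{46} (1982).

\bibitem[Pus]{Pus} O.~Pushin, \emph{Higher Chern classes and Steenrod operations in motivic cohomology}, $K$-Theory \textbf{31} (2004).

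\bibitem[Scho]{Scho} C.~Schoen, \emph{Some examples of torsion in the Griffiths group}, Math. Ann. \textbf{293} (1992).

\bibitem[Sch]{Sch} S.~Schreieder, \emph{Infinite torsion in Griffiths groups}, arXiv:2011.15047.

\bibitem[Shi]{Shi} E.~Shinder, \emph{On the motive of the group of units of a division algebra}, J. $K$-Theory \textbf{13} (2014).

\bibitem[SV]{SV} C.~Soul\'e and C.~Voisin, \emph{Torsion cohomology classes and algebraic cycles on complex projective manifolds}, Adv. Math. \textbf{198} (2005).

\bibitem[Sus]{Sus} A.~Suslin, \emph{$K$-theory and $\mathcal K$-cohomology of certain group varieties}, Adv. Soviet Math. \textbf{4} (1991).

\bibitem[TX]{TX} Z.~Tian and Z.~Xu, \emph{Integral Tate conjecture for one-cycles and local-global principle for rationally connected varieties}, arXiv:2612.03876.

\bibitem[Tot97]{Tot97} B.~Totaro, \emph{Torsion algebraic cycles and complex cobordism}, J. Amer. Math. Soc. \textbf{10} (1997).

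\bibitem[Tot16]{Tot16} B.~Totaro, \emph{Complex varieties with infinite Chow groups modulo 2}, Ann. of Math. \textbf{183} (2016).

\bibitem[Voe]{Voe} V.~Voevodsky, \emph{On motivic cohomology with $\mathbf Z/l$-coefficients}, Ann. of Math. \textbf{174} (2011).

\bibitem[Voi]{Voi} C.~Voisin, \emph{Degree 4 unramified cohomology with finite coefficients and torsion codimension 3 cycles}, in: Geometry and Arithmetic, EMS, 2012.

\end{thebibliography}

\end{document}
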